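\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{problem}[prop]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}\newcommand{\cK}{\mathcal{K}}\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\free}{\mathrm{free}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator*{\osc}{osc}
\renewcommand{\Re}{\mathrm{Re}\,}

\begin{document}

\title{On the dynamics of potentials with absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

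\begin{abstract}
The Kotani-Last conjecture asserted that an ergodic one-dimensional Schr\"odinger operator with ac spectrum has an almost periodic potential. Avila showed that the potential can in fact be weak mixing. We show that ac spectrum places no restriction at all on the measurable dynamics. Every aperiodic ergodic flow, for instance a Bernoulli flow, is isomorphic to the translation flow of a bounded potential on the line with purely ac spectrum. Every aperiodic ergodic automorphism is isomorphic to the shift of a lattice potential with an interval of purely ac spectrum.
\end{abstract}

\maketitle

\section{Introduction}

We study Schr\"odinger operators in one dimension, in the continuum form
\be
H=-\frac{d^2}{dx^2}+V \quad\text{on } L^2(\R),
\ee
and in the discrete form
\be
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+V(n)\psi_n \quad\text{on } \ell^2(\Z).
\ee
The potentials come from a continuous flow $F$, or a homeomorphism $T$, of a compact metric space $X$ carrying an ergodic measure. A continuous sampling function $v:X\to\R$ defines $V_\omega(x)=v(F_x\omega)$, or $V_\omega(n)=v(T^n\omega)$. We call $v$ \emph{faithful} if $\omega\mapsto V_\omega$ is injective. The dynamics is then conjugate to translation on its own family of potentials.

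By Kotani's theory \cite{K}, absolutely continuous (ac) spectrum forces the potential to be deterministic. The Kotani-Last conjecture predicted that it forces almost periodicity. Avila \cite{A} disproved this with weak mixing, uniquely ergodic examples, whose spectrum is purely ac in the continuum case and has an ac component in the discrete case. Other counterexamples are due to Volberg-Yuditskii \cite{VY} for Jacobi matrices, and to Damanik-Yuditskii \cite{DY} and You-Zhou \cite{YZ} in the continuum; see also \cite{D}, \cite{DLS}. As far as we know, no example that is mixing, or has positive entropy, has been given. Avila's weak mixing examples answered a question of Jitomirskaya, which is a case of the following problem, raised in the introduction of \cite{A}.

\begin{problem}
Is there a condition on the dynamics, such as mixing, Lebesgue spectrum, positive entropy or the Bernoulli property, that rules out ac spectrum for non-constant potentials? Is there one that rules out purely ac spectrum?
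\end{problem}

We show that no isomorphism invariant rules out ac spectrum, and that in the continuum none rules out purely ac spectrum. Abstract systems below act on standard probability spaces.

\begin{thm}\label{continuum}
Every aperiodic ergodic flow is isomorphic to a minimal, uniquely ergodic flow with a faithful sampling function for which the spectrum of $H_\omega$ is purely absolutely continuous for almost every $\omega$.
\end{thm}

\begin{thm}\label{discrete}
Every aperiodic ergodic automorphism is isomorphic to a minimal, uniquely ergodic homeomorphism with a faithful sampling function having the following property. There is an open interval which, for every $\omega$, lies in the spectrum of $H_\omega$ and carries purely absolutely continuous spectrum. Its mass for the density of states can be made larger than any given number below $1/2$.
\end{thm}

Periodic flows are realized by periodic potentials, so Theorem \ref{continuum} says that the flows underlying purely ac potentials are exactly all ergodic flows. They include the horocycle flows and the Bernoulli flows of every entropy, finite or infinite.

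\begin{rem}
Theorem \ref{discrete} does not give purely ac spectrum, and we do not know whether it can be improved in this way. Theorem \ref{continuum} holds for almost every $\omega$, as in the Kotani-Last conjecture, whereas the particular flow in \cite{A} has purely ac spectrum for every $\omega$. We do not address the unbounded eigenfunctions also constructed in \cite{A}.
\end{rem}

\subsection{Further perspective}

Both theorems are compatible with determinism: a real-valued process can be determined by its past and still have positive entropy. Obstructions do appear once the topological model and the regularity of $v$ are prescribed. Chaika-Damanik-Kr\"uger \cite{CDK} found interval exchanges for which every non-constant continuous $v$ gives singular spectrum. Avila-Damanik-Zhang \cite{ADZ} proved that the Lyapunov exponent vanishes only on a discrete set when $v$ is non-constant and H\"older on a subshift of finite type with a fixed point, and the measure has local product structure. Our results show that such theorems cannot follow from the measurable dynamics alone.

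A heuristic count explains the number $1/2$. Keeping a band reflectionless imposes two real conditions per state, and a lattice potential has only one parameter per site. In the continuum there is no such shortage.

\subsection{Principles of construction}

In the continuum we place a soliton at each return to a cross-section of the given flow. This records the dynamics and leaves the positive spectrum reflectionless, but the solitons carry localized states. We turn these states into bands.

Solitons of one energy form a band when they are equally spaced, the spacing being corrected by the phase shifts due to all other solitons. This is a cohomological equation, and for an arbitrary flow it has no reason to hold. However, the phase shift between two solitons is large, and very sensitive, when their energies are exponentially close. So we can impose the equation on one family of solitons by tuning the energies of a second family. The second family stays localized, and absorbs the randomness. One step converts a fixed proportion of the solitons, at the price of an arbitrarily small change of their energies. After infinitely many steps almost every soliton belongs to a band.

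The bookkeeping rests on the Its-Matveev formula \cite{IM}. Limits of reflectionless potentials go back to Lundina and Marchenko \cite{M}, and the view of a soliton gas as a limit of finite-gap potentials with thin bands is due to Venakides \cite{V} and El \cite{E}. The discrete construction is independent and much shorter. It uses high barriers to isolate one band, and the implicit function theorem to keep that band reflectionless.

\section{Continuum case: preliminaries}

\subsection{Suspension models}

\begin{lemma}\label{model}
For every $\Lambda>0$, an aperiodic ergodic flow is isomorphic to the special flow over a minimal, uniquely ergodic homeomorphism $T$ of a Cantor set $Y$, under a continuous roof $r\geq\Lambda$.
\end{lemma}

\begin{proof}
The theorems of Ambrose \cite{Am} and Jewett-Krieger \cite{J}, \cite{Kr} give such a base, with invariant measure $\mu$, and an integrable roof $r$. By a theorem of Ko\v{c}ergin \cite{Ko}, $r$ is cohomologous to a continuous function. We recall why.

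If $f\geq0$ and $\int f<c$, let $h=\sup_{N\geq0}\sum_{k<N}(f\circ T^k-c)$. Then $0\leq f+h\circ T-h\leq c$, and $\mu(h>0)\leq c^{-1}\int f$ by the maximal ergodic theorem. Hence any $f$ with $\|f\|_1\leq4^{-n}$, $n\geq1$, is cohomologous to a function bounded by $2^{-n}$, with a transfer function that vanishes off a set of measure $2^{-n}$. The bounded function is a continuous one, with the same bound, plus a remainder of $L^1$ norm at most $4^{-n-1}$. Iterate on the remainders and apply Borel-Cantelli.

A long Birkhoff average of the resulting function is continuous, positive and cohomologous to $r$, so it defines an isomorphic flow. Inducing on a small clopen set gives $r\geq\Lambda$.
\end{proof}

Fix $(Y,T,\mu,r)$ as in the lemma, where $\Lambda$ is a large absolute constant. The special flow is minimal and uniquely ergodic. The \emph{lag} between $y$ and $T^ny$ is $|n|$. For every $D$ there is a clopen set whose return times are $D$ or $D+1$; its points are the bases of \emph{windows}, which partition the orbits. Birkhoff averages converge uniformly on $Y$, and uniformly over compact subsets of $C(Y)$.

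\subsection{Bands}

We write negative energies as $-\kappa^2$. For $\lambda>0$, $\Re\kappa\geq0$ and a signed measure $\nu$, put
\[
G(\lambda,\kappa)=2\log\left|\frac{\kappa+\lambda}{\kappa-\lambda}\right|,
\qquad G\nu=\int G(\lambda,\cdot)\,d\nu(\lambda).
\]
Let $\cI$ be a finite family of disjoint, non-degenerate compact intervals in $(1,2)$, called \emph{bands}. The following functions are determined by requiring that they be constant on each band, with $\nu$ carried by the bands:
\begin{enumerate}
\item $U=2\Re\kappa+G\nu$, where each band has mass $0$;
\item for $\lambda$ in no band, $b(\lambda,\cdot)=G(\lambda,\cdot)+G\nu$, where each band has mass $0$;
\item for $\lambda$ in a band $I$, $b(\lambda,\cdot)=G\nu$, where $I$ has mass $1$ and the others have mass $0$.
\end{enumerate}
We write $U(I)$, $b(I,\cdot)$ and $b(I,J)$ with the obvious meaning. By Green's identity $b$ is symmetric. Off the bands, $b-G$ is smooth, also on the diagonal.

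These are real parts of abelian integrals. Let $g=\#\cI$ and consider the curve $w^2=z\prod_{[\alpha,\beta]\in\cI}(z-\alpha^2)(z-\beta^2)$, where $z=\kappa^2$, with $a$-cycles around the bands. Then $b(I,\cdot)=-2\Re\int_0\omega_I$, where $\omega_I$ are the holomorphic differentials with $a$-periods $2\pi i\delta_{IJ}$. Also $U=2\Re\int_0d\Omega$, where $d\Omega\sim d\kappa$ is the normalized differential of the second kind at infinity. So for real $\kappa>0$ off the bands,
\be\label{abel}
\partial_\kappa b(I,\kappa)=\frac{\kappa P_I(\kappa^2)}{w},\qquad
\partial_\kappa U(\kappa)=\frac{2\kappa P(\kappa^2)}{w}.
\ee
Here the $P_I$ are a basis of the polynomials of degree less than $g$, and $P$ is monic of degree $g$. The vanishing of the $a$-periods puts one zero of $P(\kappa^2)$ in each band. Hence $U$ is strictly increasing off the bands.

\begin{lemma}\label{float}
Let $\nu$ be carried by finitely many disjoint compact intervals $I\subset(0,\infty)$, each of mass $0$, and let $d=G\nu$ be continuous. Then $\sup|d|\leq\sum_I\osc_Id$.
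\end{lemma}

\begin{proof}
The function $d$ vanishes on the imaginary axis and at infinity. By the maximum principle it suffices to show that $\{0\}\cup\bigcup d(I)$ is connected. If it is not, then up to a change of sign it misses a regular value $t>0$ below its maximum. The flux through the boundary of $\{d>t\}$ shows that this set has positive $\nu$-mass. But it contains or misses each $I$, a contradiction.
\end{proof}

\begin{lemma}\label{thin}
Fix $\cI$ and a finite union $\cK\subset(1,2)$ of compact intervals disjoint from the bands. Add at most $L$ new bands, of length at most $e^{-40L}$, whose midpoints lie in the interior of $\cK$ and are at least $3e^{-4L}$ apart. Let $b',U'$ be the new functions. Call a point of $\cK\cup\bigcup\cI$ \emph{remote} if it is at least $e^{-4L}$ from the new midpoints. For large $L$:
\begin{enumerate}
\item $|U'-U|\leq e^{-20L}$, and $b'(J,J)=2\log(1/|J|)+O(1)$ for each new band $J$.
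\item $|(b'-b)(\kappa,\lambda)|\leq e^{-20L}$ if each of $\kappa,\lambda$ is remote or a new midpoint, unless they are the same new midpoint.
\item $|\partial_\lambda(b'-b)(\kappa,\lambda)|\leq e^{-10L}$ if $\kappa$ is the midpoint of an old or new band and $\lambda\in\cK$ is at least $2e^{-4L}$ from the new midpoints.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\kappa$ is remote, $b(\kappa,\cdot)$ oscillates by $O(e^{-36L})$ on each new band. Lemma \ref{float} then gives $|b'(\kappa,\cdot)-b(\kappa,\cdot)|=O(Le^{-36L})$ on the whole half-plane. The same applies to $U$.

Let $J$ be a new band with midpoint $h$, and let $p$ be the average of $b(\lambda,\cdot)$ over the arcsine distribution of $\lambda\in J$. On $J$, the function $p$ is $2\log(4/|J|)$ plus a function with bounded Lipschitz norm. At distance at least $e^{-4L}$ from $h$, we have $p=b(h,\cdot)+O(e^{-36L})$. So $p$ oscillates by $O(e^{-36L})$ on each new band, and Lemma \ref{float} gives $|b'(J,\cdot)-p|=O(Le^{-36L})$.

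This proves (1) and (2). The gradient estimate for harmonic functions, on a disk of radius $e^{-4L}$, gives (3).
\end{proof}

\subsection{Finite-gap potentials}

Let $m_\pm$ be the Weyl functions of a bounded potential, normalized to be Herglotz. The potential is \emph{reflectionless} on an open interval $\Delta$ if $m_+$ on $\C^+$ and $-m_-$ on $\C^-$ extend to one holomorphic map $\C^+\cup\Delta\cup\C^-\to\C^+$. The Weyl matrix is then continuous up to $\Delta$, so the spectrum is purely ac in $\Delta$. By normal families, this property passes to locally uniform limits of uniformly bounded potentials; compare \cite{R}.

The matrix $(-b(I,J))$ is the period matrix of our curve, and $(U(I))$ is the vector of $b$-periods of $d\Omega$. So the Its-Matveev formula (\cite{IM}; see \cite[Chapter 3]{B} and \cite[Chapter 1]{GH}) takes the following form.

\begin{prop}\label{its}
There is a constant $c=c(\cI)$ such that, for every $\varphi\in\R^\cI$, the potential $V=c-2(\log\vartheta)''$, where
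\[
\vartheta(x)=\sum_{n\in\Z^\cI}\exp\Big(-\frac12\sum_{I,J}b(I,J)n_In_J+\sum_In_I\big(\varphi_I+xU(I)\big)\Big),
\]
has spectrum $[0,\infty)\cup\{-\kappa^2:\kappa\in\bigcup\cI\}$ and is reflectionless on the interior of each component.
\end{prop}

By the trace formula, $|V|$ is at most the absolute value of the bottom of the spectrum plus the total length of the gaps. Thus $|V|\leq8$.

\subsection{Separation}

A \emph{configuration} is a continuous function $\lambda:Y\to(1,2)$ together with finitely many disjoint non-empty clopen sets, called \emph{classes}. On each class, $\lambda$ is constant and the return time varies by a factor of at most $2$. We call $\lambda(y)$ the \emph{value} of $y$, and write $y\sim y'$ if $y,y'$ lie in a common class. Put
\[
a_k(\lambda)=\sup\Big\{\log\frac1{|\lambda(y)-\lambda(T^ny)|}:\ 0<|n|\leq2^k,\ y\not\sim T^ny\Big\},
\]
and $\cost(\lambda)=\sum_{k\geq0}2^{-k}a_k(\lambda)$.

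\begin{lemma}\label{sums}
Suppose that the cost is finite. Fix $y$, $N\geq1$ and $l\geq0$. Let $d_n=-\log|\lambda(y)-\lambda(T^ny)|$, and let $\sum'$ run over $0<|n|\leq N$ with $T^ny\not\sim y$. Then
\[
{\sum}'(d_n-a_l-1)_+\leq4N\sum_{k>l}2^{-k}a_k,\qquad
{\sum}'(2d_n+4)\leq(8\cost(\lambda)+12)N.
\]
\end{lemma}

\begin{proof}
Let $A_k$ be the set of $n$ in the sum with $d_n>a_k+1$. Its elements satisfy $|n|>2^k$. Suppose that two of them are within $2^k$ of each other. Their values differ by less than $e^{-a_k}$, so they lie in a common class, whose return times are then at most $2^{k+1}$. This class does not contain $y$, but has a point at lag at most $2^k$ from $y$. That contradicts the definition of $a_k$.

Hence $\#A_k\leq2N2^{-k}$. The first bound follows from $(d_n-a_l-1)_+\leq\sum_{k\geq l}(a_{k+1}-a_k)1_{A_k}(n)$. The second follows from the first with $l=0$.
\end{proof}

The next lemma separates values that depend on a free parameter.

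\begin{lemma}\label{spread}
Let $k_*\geq0$ and $0<\sigma\leq1$. To each $z$ in a clopen set $Z$ attach a \emph{group} $\{T^nz:n\in A(z)\}$, where $A(z)\subset\{0,\dots,2^{k_*}\}$ is locally constant and the groups are disjoint. Suppose that points outside the groups have given values, depending continuously on the point. Suppose that each point $y$ in a group has a value $\lambda_t(y)$, continuous in $(t,y)$ for $t\in[0,1]$, with
\[
\sigma|t-t'|\leq|\lambda_t(y)-\lambda_{t'}(y)|\leq|t-t'|.
\]
Then there is a continuous $t:Z\to[0,1]$ with the following property. Give the group of $z$ the parameter $t(z)$, and call the resulting values $\lambda$. If $k\geq k_*$, $0<|n|\leq2^k$, $y$ is in a group and $T^ny$ is not in the same group, then
\be\label{sep}
\log\frac1{|\lambda(y)-\lambda(T^ny)|}\leq(k-k_*+1)\Big(3k+5+\log\frac1\sigma\Big).
\ee
Given a finite clopen partition $\cQ$ of $Z$, we can also make the images under $t$ of its atoms disjoint.
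\end{lemma}

\begin{proof}
Let $N_k=\lceil100\cdot8^k/\sigma\rceil$, $\ell_{k_*-1}=1$ and $\ell_k=\ell_{k-1}/N_k$. We choose nested intervals $I_k(z)=[j\ell_k,(j+1)\ell_k]\subset[0,1]$, locally constant in $z$, and let $t(z)$ be their intersection.

At step $k$, color $Z$ by finitely many clopen sets so that distinct points at lag at most $2^{k+1}$ have different colors. Treat the colors in turn. For $z$ of the current color, at most $4\cdot4^k$ pairs $(y,T^ny)$ as in the statement have $y$ in the group of $z$. Consider those where $T^ny$ is in no group, or in a group already treated at this step. The final value of $T^ny$ is then confined to an interval of length $\ell_k$. We ask that $\lambda_t(y)$ stay at least $2\ell_k$ from this interval for $t\in I_k(z)$.

Each pair excludes at most $7/\sigma$ of the $N_k$ subintervals of $I_{k-1}(z)$. So at most $28\cdot4^k/\sigma$ are excluded, and a choice exists. It works on a clopen neighborhood of $z$ with margin $\ell_k$, so we can choose locally constantly. The remaining pairs are handled when the other group is treated. The final separation is at least $\ell_k$, which gives (\ref{sep}).

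For the last claim, take one step with $2^k\geq\#\cQ$, and on the $i$-th atom allow only indices $j\equiv2i$ modulo $2\#\cQ$. At least $50\cdot4^k/\sigma-1$ candidates remain, which is enough.
\end{proof}

Throughout, $C$ denotes absolute constants. The sum over $k\geq k_*$ of $2^{-k}$ times the right side of (\ref{sep}) is at most
\be\label{price}
C2^{-k_*}\big(1+k_*+\log(1/\sigma)\big).
\ee
In particular, take every point as its own group, with $k_*=0$ and $\lambda_t=(5+t)/4$. We get a configuration $\lambda_0$ with no classes, whose cost is at most an absolute constant $C_0$. Put $C_1=8(C_0+2)+12$. The constant $\Lambda$ is taken large in terms of $C_1$.

\section{Continuum case: turning solitons into bands}

\subsection{States}

A \emph{state} consists of a family of bands $\cI$, a configuration $\lambda$, and continuous functions $\varphi_I:Y\to\R$, $I\in\cI$, subject to two conditions. First, the classes are the sets $Y_I=\lambda^{-1}(I)$, the value on $Y_I$ is the midpoint of $I$, and the set $Y_\free$ of the remaining, \emph{free}, points is non-empty. Second,
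\be\label{phase}
\varphi_I(Ty)-\varphi_I(y)=U(I)r(y)-b(I,\lambda(y)),\qquad I\in\cI.
\ee
This is the equal spacing condition of the introduction. Put $\zeta=\varphi_I-\frac12b(I,I)$ on $Y_I$ and $\zeta=0$ on $Y_\free$. For $y\not\sim y'$ put $\rho(y,y')=(b-G)(\lambda(y),\lambda(y'))$. The \emph{data} of the state are the continuous functions $\lambda$, $U\circ\lambda$, $\zeta$ and $\rho$. The state is \emph{tame} if
\[
\cost(\lambda)\leq C_0+1,\qquad|\zeta|\leq1,\qquad|\rho|\leq1,\qquad|U\circ\lambda-2\lambda|\leq1.
\]
The configuration $\lambda_0$, with no bands, is a tame state.

\begin{prop}\label{step}
There is an absolute constant $\gamma_0>0$ with the following property. Consider a tame state, put $m=\mu(Y_\free)$, and let $0<\gamma\leq\gamma_0$ and $\epsilon>0$. Then there is a state $(\cI',\lambda',\varphi')$ with $\cI'\supset\cI$ and $Y'_I=Y_I$ for $I\in\cI$, such that:
\begin{enumerate}
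\item The data change by less than $\epsilon$ where both are defined. The new bands have length less than $\epsilon$, and their classes have return times greater than $1/\epsilon$.
\item $\cost(\lambda')\leq\cost(\lambda)+C\gamma$.
\item $\mu(Y'_\free)\leq\frac{19}{20}m$.
\item The set $\lambda'(Y_\free)$ and the new bands are covered by finitely many open intervals $K$, of length less than $1$, with $\sum1/\log(1/|K|)\leq3m/\gamma$.
\item If $U'(\lambda'(T^py))=U'(\lambda'(T^py'))$ for all $p\in\Z$, then $y$ and $y'$ are at distance less than $\epsilon$ in $Y$.
\end{enumerate}
\end{prop}

\subsection{The construction}

We now prove Proposition \ref{step}. Let $\cK$ be as in Lemma \ref{thin}, with $\lambda(Y_\free)$ in its interior. After Step 1 we choose a large integer $k_0$, and then a multiple $L$ of $6$ that is large in terms of $k_0$. We write $o(1)$ for quantities that these choices make arbitrarily small, and $o(L)$ for $L\cdot o(1)$. Constants $A$ may depend on $r$, the state, $\gamma$ and Step 1, but not on $k_0$ or $L$. Vectors carry the maximum norm.

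Twice we shall solve a system
\be\label{system}
s=\alpha(z)+\cE(z,s,t),\qquad t\in[0,1],
\ee
where $z$ is the base of a window. All terms will be continuous, the right side will map a closed box into itself, and $\partial_s\cE$, $\partial_t\cE$ will have norm at most $1/20$. By the contraction principle, the solution is continuous in $(z,t)$ and $|\partial_ts|\leq1/10$. So each $s_j\pm t$ is monotone in $t$, with speed between $1/2$ and $2$. This is what lets us apply Lemma \ref{spread} to exact solutions.

\medskip
\noindent{\it Step 1: controllers.}
Let $g=\#\cI$ and $u(\kappa)=(b(I,\kappa))_{I\in\cI}$. If $g=0$, there are no controllers and the equations for old bands below are void.

Free points on one orbit have distinct values, so we can pick distinct $\kappa_1,\dots,\kappa_g\in\lambda(Y_\free)$. By (\ref{abel}), the matrix $\cJ$ with columns $\partial_\kappa u(\kappa_j)$ is invertible. Let $\mathbf e_j$ be the coordinate vectors. Choose disjoint open intervals $K_j\subset\cK$, centered at $\kappa_j$, so short that
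\be\label{jac}
|\cJ^{-1}\partial_\kappa u-\mathbf e_j|\leq\frac1{100g}\ \text{ on }K_j,
\qquad\sum_j\frac1{\log(1/|K_j|)}\leq\frac m\gamma.
\ee
Cut the orbits into \emph{short windows} of length $D$ or $D+1$. For large $D$, minimality lets us select in each of them, locally constantly, two points $y_j^\pm$ with values in the middle third of $K_j$, for every $j$. These are the \emph{controllers}. We take $D$ so large that they have measure at most $m/2$.

\medskip
\noindent{\it Step 2: homes.}
Write $a=a_{k_0}(\lambda)$ and $\delta=2^{-k_0}e^{-a}$. Since the cost is finite,
\be\label{delta}
\delta e^{a}=o(1),\qquad2^{-k_0}\log(1/\delta)=o(1).
\ee
Partition the free points that are not controllers into non-empty clopen sets $Y^i$, indexed by some integers $i$, with $|\lambda-i\delta|\leq\delta$ on $Y^i$.

Cut the orbits into \emph{long windows} of length $L$ or $L+1$. Cut each of these into six consecutive \emph{parts}, numbered $1$ to $6$, of length $L/6$ or, for the last one, possibly $L/6+1$. Each part contains between $\mu(Y^i)L/7$ and $\mu(Y^i)L/5$ points of $Y^i$. The $j$-th of them is at lag $j/\mu(Y^i)+o(L)$ from the start of the part. If the number of the part has parity $\pi\in\{0,1\}$, we give this point the \emph{home}
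\[
h(i,\pi,j)=\delta\Big(i+\frac\pi2+\frac{\{j\sqrt2\}}4\Big).
\]
There are at most $mL$ homes.

Points with the same home are at lag greater than $L/6$. Points at lag $n$ with different homes have homes at least $\delta/(16n)$ apart. Indeed, homes with different $(i,\pi)$ are $\delta/4$ apart. If $(i,\pi)$ is the same, the points are in the same part or at lag greater than $L/6$, so $|j-j'|\leq n$. Then use that $(j-j')\sqrt2$ is at least $1/(4|j-j'|)$ from $\Z$. This argument also shows that any two homes are at least $\delta/(3L)$ apart.

A home $h=h(i,1,j)$ with $j\leq\mu(Y^i)L/7$ is used exactly three times in every long window. The points with this home form a \emph{comb}. In each window, its point in part $1$ is the \emph{member}, and its points $y_h^+,y_h^-$ in parts $3$ and $5$ are the \emph{shifters}. The return times to a comb are $L/3+o(L)$, and those to its members are $L+o(L)$. The number of combs is between $mL/15$ and $L$.

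All other points with a home are \emph{spares}. Give each comb point its home as value, and each spare the value $\text{home}+e^{-\gamma L}t$. Apply Lemma \ref{spread}, with each spare as its own group, $k_*=\lfloor\log_2(L/6)\rfloor$ and $\sigma=e^{-\gamma L}$. Take $\cQ$ so fine that, for $0\leq p\leq L$, the image under $T^{-p}$ of each atom has diameter less than $\epsilon$. Call the resulting function $\lambda^1$. It equals $\lambda$ on the controllers and on the old classes, and $|\lambda^1-\lambda|\leq3\delta$.

\medskip
\noindent{\it Step 3: restoring the old equations.}
In each short window put $\lambda^2(y_j^\pm)=\lambda(y_j^\pm)+\delta(s_j\pm t)$, and keep $\lambda^2=\lambda^1$ elsewhere. We require that $u\circ\lambda^2$ and $u\circ\lambda$ have the same sum over the window.

Multiply this equation by $(2\delta\cJ)^{-1}$. By (\ref{jac}) it takes the form (\ref{system}), with $|\alpha|\leq A$, $\cE(z,0,0)=0$, and derivatives of $\cE$ of norm at most $1/100$. We solve it on the box $|s|\leq2A+1$. Then we choose $t$ by Lemma \ref{spread}, with the controllers of a short window as a group, $k_*=k_0$ and $\sigma=\delta/2$.

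Now $|\lambda^2-\lambda|\leq A\delta$. The function $u\circ\lambda^2-u\circ\lambda$ is the coboundary of a continuous function of size $A\delta$. So (\ref{phase}) holds for $\lambda^2$, with continuous functions $\varphi^2_I=\varphi_I+o(1)$.

Regard $\lambda^2$ as a configuration whose classes are the old classes and the combs. By (\ref{delta}), $a_k(\lambda^2)\leq a_k(\lambda)+o(1)$ uniformly for $k\leq k_0$. For $k>k_0$, two inequivalent points at lag at most $2^k$ fall under one of these cases.
\begin{enumerate}
\item One is in an old class. The values are at least $1/A$ apart.
\item They have different homes. The values are at least $\delta2^{-k}/32$ apart.
\item They are controllers of one short window. The values are at least $e^{-a}/2$ apart.
\item One is a controller and the other is outside its group. Then (\ref{sep}) holds with $k_*=k_0$ and $\sigma=\delta/2$.
\item They are spares with the same home. Then $2^k>L/6$, and (\ref{sep}) holds with the parameters of Step 2.
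\end{enumerate}
By (\ref{price}) and (\ref{delta}), the first four cases contribute $o(1)$ to the cost, and the last contributes $C\gamma+o(1)$. Thus
\be\label{tail}
\sum_{k>k_0}2^{-k}a_k(\lambda^2)\leq C\gamma,\qquad
\cost(\lambda^2)\leq\cost(\lambda)+C\gamma\leq C_0+2,
\ee
if $\gamma_0$ is small. For $2^k\leq4L$ and fixed $k_0$, the first four cases give logarithmic bounds $O(\log^2L)$. Therefore:
\begin{itemize}
\item[$(*)$] Two points at lag at most $2L$ that share neither a home nor an old class have $\lambda^2$-values at least $e^{-\gamma L/10}$ apart.
\end{itemize}
In particular, the home of a comb is at least $e^{-\gamma L/10}$ from the value of every point outside that comb.

\medskip
\noindent{\it Step 4: the new bands.}
For a comb $h$ and a long window with base $z$, let $S_h(z)$ be the orbit segment from the member in this window up to, but excluding, the next member. It has $L+o(L)$ points. Put
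\[
\Xi_h(z)=U(h)\sum_{y\in S_h(z)}r(y)-\sum_{y\in S_h(z),\ y\notin\text{comb }h}b(h,\lambda^2(y)).
\]
We claim that, for an absolute constant $C_2\geq2$,
\be\label{osc}
\osc_z\Xi_h\leq M:=C_2\gamma L,\qquad\min_z\Xi_h\geq100L.
\ee

The first sum is $L\int r\,d\mu+o(L)$. For the second, write
\[
b(\kappa,\kappa')=\tilde b(\kappa,\kappa')+2\Big(\log\frac1{|\kappa-\kappa'|}-a-2\Big)_+.
\]
The function $\tilde b$ has Lipschitz constant at most $Ae^a$ on $\cK\times\cK$. By (\ref{delta}), replacing $\lambda^2$ by $\lambda$ changes each $\tilde b$-term by $o(1)$. The functions $\tilde b(\kappa,\lambda(\cdot))$, $\kappa\in\cK$, form a compact subset of $C(Y)$ that does not depend on $L$. So the $\tilde b$-terms add up to $L\int\tilde b(h,\lambda)\,d\mu+o(L)$; the three omitted points contribute $o(L)$. Since $a+2\geq a_{k_0}(\lambda^2)+1$, Lemma \ref{sums} and (\ref{tail}) bound the sum of the remaining terms by $C\gamma L$. This proves the first inequality.

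Tameness gives $U(h)\geq1-o(1)$ and $b(h,\lambda^2(y))\leq4-2\log|h-\lambda^2(y)|$. By Lemma \ref{sums}, $\Xi_h\geq\Lambda L/2-2C_1L$. This gives the second inequality for large $\Lambda$.

Take $\gamma_0\leq1/C_2$, so that $2\gamma L\leq M\leq L$. Let $J_h$ be the interval with midpoint $h$ whose length is given by
\be\label{width}
2\log(1/|J_h|)=\min_z\Xi_h-8M.
\ee
Then $|J_h|\leq e^{-40L}$. Let $\cI'$ consist of the old bands and the $J_h$. Lemma \ref{thin} applies to it.

\medskip
\noindent{\it Step 5: restoring all equations.}
Put $\eta=e^{-M/2}$. In each long window, select the first short window contained in part $4$, and let $y_j^\pm$ now denote its controllers. Define
\[
\lambda'(y_j^\pm)=\lambda^2(y_j^\pm)+\eta(s_j\pm t),\qquad
\lambda'(y_h^\pm)=h+\exp\big(-s_h\mp(1+t)\big),
\]
on the box $|s_j|\leq1$, $M\leq s_h\leq3M$. Keep $\lambda'=\lambda^2$ elsewhere. By $(*)$, all values other than those of members are at least $2e^{-4L}$ from the new midpoints. We require
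\begin{align}
\sum_{\text{window}}\big(U'(I)r-b'(I,\lambda')\big)&=\sum_{\text{window}}\big(U(I)r-b(I,\lambda^2)\big),&&I\in\cI,\label{old}\\
\sum_{S_h(z)}\big(U'(J_h)r-b'(J_h,\lambda')\big)&=0,&&h\text{ a comb}.\label{new}
\end{align}
Only points in parts $3$, $4$ and $5$ have moved. So the equations attached to $z$ involve only the unknowns of that window.

Multiply (\ref{old}) by $(2\eta\cJ)^{-1}$. By (\ref{jac}), the controllers contribute $(s_j)_j$ plus an error that vanishes when all $s_j$ and $t$ vanish, and has derivatives of norm at most $1/100$. The shifters contribute $O(ALe^{-M}/\eta)=o(1)$ in $C^1$. By Lemma \ref{thin}, the change from $b,U$ to $b',U'$ contributes $o(1)$ in $C^1$. Here and below, derivatives are measured in operator norm.

In (\ref{new}), the member contributes $-b'(J_h,J_h)$. Its two shifters contribute $-4s_h-\beta_h+o(1)$ in $C^1$, where $\beta_h$ is a constant with $|\beta_h|\leq A$; the terms $\pm2(1+t)$ cancel. Every other moved point stays at least $\frac12e^{-\gamma L/10}$ from $h$. So together they change the sum by $O\big(Ae^{\gamma L/10}(\eta+Le^{-M})\big)=o(1)$ in $C^1$. Using Lemma \ref{thin} again, (\ref{new}) becomes
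\[
4s_h=\Xi_h(z)-b'(J_h,J_h)-\beta_h+o(1).
\]
By (\ref{osc}) and (\ref{width}), the right side lies in $[8M-A,9M+A]$.

Thus (\ref{old}) and (\ref{new}) form a system (\ref{system}) that maps the box into itself. We solve it, and choose $t$ by Lemma \ref{spread}. The moved points of a long window form a group, $k_*=\lceil\log_2L\rceil$ and $\sigma=e^{-4M}$.

The class of $J_h$ is the set of members of the comb $h$. By (\ref{new}), equation (\ref{phase}) for $J_h$ has a continuous solution with $\zeta'=0$ on this class. In (\ref{old}), the absolute values of the differences between corresponding terms add up to $o(1)$. So (\ref{phase}) for an old band has a continuous solution $\varphi'_I=\varphi_I^2+o(1)$. We have constructed a state.

\medskip
\noindent{\it Step 6: verification.}
Property (1) follows from $|\lambda'-\lambda|=o(1)$, Lemma \ref{thin} and the estimate on $\varphi'_I$. The members have measure at least $(mL/15)/(L+1)\geq m/20$, which gives (3). For (4), use the $K_j$ and the intervals of radius $2e^{-\gamma L}$ around the homes. The sum is at most $m/\gamma+mL/(\gamma L-\log4)\leq3m/\gamma$.

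For (2), only pairs containing a point moved in Step 5 need attention. Points move by at most $2e^{-\gamma L}$. If the lag is at most $2L$ and the two points do not share a home, then by $(*)$ their separation changes by a factor $1+o(1)$. If they share a home and a long window, their lag exceeds $L/6$ and their separation is at least $e^{-4M}$. In all other cases their lag exceeds $L/6$ and they are not in one group, so (\ref{sep}) applies with $k$ replaced by $\max(k,k_*)$. By (\ref{price}), the cost grows by at most $C(M+\log L)/L+o(1)\leq C\gamma$. Together with (\ref{tail}), this gives (2).

For (5), recall that $U'$ is strictly increasing off the bands. So the hypothesis gives $\lambda'(T^py)=\lambda'(T^py')$ for all $p$. Fix a home $h_*=h(i,0,1)$. It is used in every even part, by spares. By $(*)$, these spares are the only points with values in $[h_*,h_*+e^{-\gamma L}]$. Choose $0\leq p\leq L$ such that $T^py$ is one of them. Then so is $T^py'$, with the same parameter $t$. Hence the two lie in the same atom of $\cQ$, and (5) follows. \qed

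\section{Continuum case: passing to the limit}

\subsection{The sequence of states}

Starting from $\lambda_0$, apply Proposition \ref{step} repeatedly, with parameters $\gamma_n=\gamma_*/n^2$ and $\epsilon_n$. Take $\gamma_*$ small and $\sum\epsilon_n\leq1$, so that all states are tame. The free sets decrease, and stage $n$ starts with free measure $m_n\leq(19/20)^{n-1}$. The data converge uniformly. Let $U_\infty$ be the limit of $U\circ\lambda$. By making each $\epsilon_n$ small in terms of the earlier stages, we ensure:
\begin{itemize}
\item[(a)] All bands created at stage $n$ or later lie in the intervals given by (4) at stage $n$.
\item[(b)] If $U_\infty(T^py)=U_\infty(T^py')$ for all $p$, then $y=y'$.
\end{itemize}
For (a), note that (4) is an open cover of a compact set. For (b), note that (5) is stable under small uniform perturbations of $f=U'\circ\lambda'$. Indeed, $\sup_p|f(T^py)-f(T^py')|$ is lower semicontinuous, so it has a positive minimum on the compact set of pairs at distance at least $\epsilon_n$.

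\subsection{The tau function}

Fix $y$, and define $x_p$ by $x_0=0$ and $x_{p+1}=x_p+r(T^py)$. For the $n$-th state put
\begin{gather*}
U_p=U(\lambda(T^py)),\qquad b_{pq}=b(\lambda(T^py),\lambda(T^qy)),\\
\ell_p(x)=U_p(x-x_p)+\zeta(T^py).
\end{gather*}
Let $O_0$ be the set of negative integers. Consider the sets $O\subset\Z$ for which $S=O\triangle O_0$ is finite. An \emph{inversion} of $O$ is a pair $q<p$ with $q\notin O$ and $p\in O$. If some inversion has $T^qy\sim T^py$, put $W_n(O,y,x)=0$. Otherwise put
\[
W_n(O,y,x)=\exp\Big(\sum_{p\in O\smallsetminus O_0}\ell_p(x)-\sum_{p\in O_0\smallsetminus O}\ell_p(x)+\sum_{\text{inversions}}b_{pq}\Big).
\]

Every inversion has an endpoint in $S$. Charge it to such an endpoint $p$ with $|p|$ maximal. The lag of the inversion is then at most $2|p|$. By tameness and Lemma \ref{sums}, the last sum is at most $2C_1\sum_{p\in S}|p|$. Since $1\leq U_p\leq5$ and $|x_p|\geq\Lambda|p|$, we get
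\be\label{dom}
|W_n(O,y,x)|\leq\prod_{p\in S}\exp\big(5|x|+1-(\Lambda-2C_1)|p|\big),\qquad x\in\C.
\ee
The right side is summable over $S$.

For fixed $O$, the function $W_n$ is continuous in $y$, and converges to a limit $W$, uniformly in $y$ and locally uniformly in $x$. Indeed, the data converge, and the bound on the cost keeps the values in an inversion apart. Moreover, late classes have long return times, so they cannot contain an inversion of $O$. Hence
\[
\tau_y(x)=\sum_OW(O,y,x)
\]
is entire in $x$, jointly continuous, and at least $1$ for real $x$. The inversions of $O$ do not depend on the position of the origin. So, with the limiting $\ell_0$,
\be\label{equiv}
\tau_{Ty}(x)=e^{-\ell_0(x+r(y))}\,\tau_y(x+r(y)).
\ee

\begin{lemma}\label{theta}
Sum $W_n(O,y,x)$ over those $O$ for which no $T^py$, $p\in S$, is free in the $n$-th state. The result is the function $\vartheta$ of Proposition \ref{its}, for the bands of that state and $\varphi=(\varphi_I(y))_I$.
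\end{lemma}

\begin{proof}
In a non-zero term, $O$ meets the visits to each $Y_I$ in a left half-line. Such sets correspond bijectively to vectors $(n_I)\in\Z^\cI$, where $n_I$ is the number of visits to $Y_I$ in $O\smallsetminus O_0$ minus the number in $O_0\smallsetminus O$. Both terms equal $1$ at $O=O_0$. So it suffices to compare their change when $n_I$ increases by $1$.

This adds to $O$ the first visit $p\notin O$ to $Y_I$. The logarithm of $W_n$ increases by
\[
\ell_p(x)+\sum_qb_{pq}\big(1_{q<p}-1_O(q)\big).
\]
The logarithm of the term of $\vartheta$ increases by
\[
xU(I)+\varphi_I(y)-\tfrac12b(I,I)-\sum_qb_{pq}\big(1_O(q)-1_{q<0}\big).
\]
Summing (\ref{phase}) between $0$ and $p$ gives
\[
\varphi_I(y)-\tfrac12b(I,I)=\zeta(T^py)-U_px_p+\sum_qb_{pq}\big(1_{q<p}-1_{q<0}\big),
\]
so the two increments agree.
\end{proof}

\subsection{The spectrum and the dynamics}

\noindent{\it Proof of Theorem \ref{continuum}.}
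For almost every $y$, each point of the orbit of $y$ eventually stops being free. For such $y$, the functions $\vartheta$ of Lemma \ref{theta} converge to $\tau_y$ locally uniformly on $\C$, by (\ref{dom}). The finite-gap potentials are bounded by $8$, so their constants $c(\cI)$ are bounded. Let $c$ be a limit of these constants along a subsequence, and define, for every $y$,
\[
V_y=c-2(\log\tau_y)''.
\]
By (\ref{equiv}), $V_{Ty}(x)=V_y(x+r(y))$. So $v(y,t)=V_y(t)$ is a continuous sampling function for the special flow.

\medskip
\noindent{\it The spectrum is purely ac.}
For almost every $y$, $V_y$ is a locally uniform limit of the finite-gap potentials above. Hence it is reflectionless on $(0,\infty)$ and on the interior of the image of every band under $\kappa\mapsto-\kappa^2$. Its spectrum is purely ac on these open intervals. By strong resolvent convergence, its spectrum lies in the closure of their union. Let $\mathcal N$ be this closure minus the open intervals.

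By (a), for every $n$, the set $\mathcal N$ is covered by finitely many points and the images of the closures of the intervals $K$ of stage $n$. The density of states of a bounded ergodic potential is log-H\"older continuous \cite{CS}: it gives mass $O(1/\log(1/|\Delta|))$ to a short interval $\Delta\subset[-4,0]$. So the mass of $\mathcal N$ is $O(m_n/\gamma_n)$, which tends to $0$.

This mass is the expected trace of $\chi1_{\mathcal N}(H_\omega)\chi$, where $\chi$ is the indicator of a unit interval. By stationarity, $1_{\mathcal N}(H_\omega)=0$ almost surely. So the spectrum is almost surely purely ac.

\medskip
\noindent{\it The sampling function is faithful.}
Now let $U_p=U_\infty(T^py)$ and $\xi(O)=\sum_{O\smallsetminus O_0}U_p-\sum_{O_0\smallsetminus O}U_p$. For real $x$, let $P_{y,x}$ be the probability measure proportional to $\sum_OW(O,y,x)\delta_{\xi(O)}$. Its Laplace transform is $\tau_y(x+\cdot)/\tau_y(x)$. Say that $\xi$ \emph{dominates at $x$} if $P_{y,x}(\{\xi\})>1/2$. Put $\xi_k=\xi(\{p:p<k\})$, so that $\xi_{k+1}-\xi_k=U_k\geq1$.

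For $x_{-1}\leq x\leq0$, the proof of (\ref{dom}) gives
\[
W(O,y,x)\leq\prod_{p\in S}\exp\big(1+2C_1|p|-|x-x_p|\big).
\]
The term $S=\emptyset$ equals $1$. For large $\Lambda$, the terms other than $S=\emptyset,\{-1\},\{0\}$ add up to at most $1/100$. At $x=x_{-1}/2$, the terms $S=\{-1\}$ and $S=\{0\}$ are also at most $1/100$.

Translating, we see that only $\xi_{k-1},\xi_k,\xi_{k+1}$ can dominate on $[x_{k-1},x_k]$, and that $\xi_k$ dominates at the midpoint. So the numbers that ever dominate are exactly the $\xi_k$, and each does so on a bounded non-empty set.

Suppose that $V_y(\cdot+t)=V_{y'}(\cdot+t')$. Then $\log\tau_y(\cdot+t)-\log\tau_{y'}(\cdot+t')$ is affine. So $P_{y,x+t}$ and $P_{y',x+t'}$ differ by a translation that does not depend on $x$. This translation matches the two sequences $(\xi_k)$, up to a shift of the index. Replacing $(y',t')$ by an equivalent pair, we may assume that there is no shift. Then $U_\infty(T^py)=U_\infty(T^py')$ for all $p$, and $y=y'$ by (b). The bounded non-empty set on which $\xi_0$ dominates is then invariant under translation by $t-t'$. Hence $t=t'$. \qed

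\section{Discrete case: arbitrary dynamics}

By the Jewett-Krieger theorem, we may assume that $T$ is a minimal, uniquely ergodic homeomorphism of a Cantor set $Y$, with invariant measure $\mu$. Cut the orbits into windows of length $2N+1$ or $2N+2$. Cut each window into one or two blocks of length $3$ and further blocks of length $2$. Let $Z$ be the clopen set of first points of blocks, and $S$ its first return map. For large $N$, $\mu(Z)$ is close to $1/2$. Points of $Z$ are \emph{wells}, and the rest of each block is a \emph{barrier}. Fix a continuous injective $f:Z\to[1,2]$.

\subsection{Eliminating the barriers}

Let $\epsilon>0$ be small, and let $a,b\in C(Z)$ be close to $1$ and $0$. For $y\in Z$, according to whether its block has length $2$ or $3$, put
\[
v(Ty)=\frac1{\epsilon^2a(y)},\qquad\text{or}\qquad
v(Ty)=\frac{f(y)}\epsilon,\quad v(T^2y)=\frac1{\epsilon f(y)a(y)}.
\]
Let $H_y$ be the restriction of the operator to this barrier. Let $\Gamma^{ll}_y(E)$, $\Gamma^{rr}_y(E)$, $\Gamma^{lr}_y(E)$ be the entries of $(E-H_y)^{-1}$ at its left and right endpoints. At the wells put
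\[
v(y)=\epsilon^2b(y)-\Gamma^{ll}_y(0)-\Gamma^{rr}_{S^{-1}y}(0).
\]
Then $v$ is continuous. It is $O(\epsilon)$ on the wells and at least $1/(3\epsilon)$ on the barriers. So a potential determines its blocks of length $3$, and the values of $f$ at their wells. Hence $v$ is faithful.

Let $E=\epsilon^2u$ with $|u|\leq4$. A solution of $H\psi=E\psi$ is determined on each barrier by its values at the two adjacent wells. Its values $\psi_n$ at the successive wells $S^ny$ satisfy
\be\label{jacobi}
\alpha_n\psi_{n+1}+\alpha_{n-1}\psi_{n-1}=(u-\beta_n)\psi_n,
\ee
where subscripts on coefficients mean evaluation at $S^ny$, and
\begin{gather*}
\alpha(u,y)=\epsilon^{-2}\Gamma_y^{lr}(\epsilon^2u),\\
\beta(u,y)=\epsilon^{-2}\big(v(y)+\Gamma_y^{ll}(\epsilon^2u)+\Gamma^{rr}_{S^{-1}y}(\epsilon^2u)\big).
\end{gather*}
The barrier resolvents have norm $O(\epsilon)$, so they vary by $O(\epsilon^4)$ over these energies. With the explicit formula for $\Gamma^{lr}$, this gives
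\be\label{close}
\alpha^2=a^2+O(\epsilon^2),\qquad\beta=b+O(\epsilon^2).
\ee
These estimates are uniform for complex $|u|\leq4$, and for complex $(a,b)$ near $(1,0)$.

\subsection{An invariant quadratic form}

Let $\cA$ be the Banach algebra of power series $\sum F_ku^k$, with real $F_k\in C(Z)$ and $\sum3^k\|F_k\|<\infty$. The equations below are of the kind satisfied by the Green function of a finite-gap Jacobi matrix \cite{T}.

\begin{lemma}\label{form}
For small $\epsilon$ there are $a,b\in C(Z)$ and $g,h\in\cA$, tending to $1,0,1,u/2$ as $\epsilon\to0$, such that
\be\label{inv}
h+h\circ S^{-1}=(u-\beta)g,\qquad\alpha^2g\,(g\circ S)-h^2=1-\frac{u^2}4.
\ee
\end{lemma}

\begin{proof}
Consider the map into $\cA^2$ given by
\[
\Phi_\epsilon(g,h,a,b)=\Big((u-\beta)g-h-h\circ S^{-1},\ h^2-\alpha^2g\,(g\circ S)+1-\frac{u^2}4\Big).
\]
By (\ref{close}) and Cauchy's estimates, $\Phi_\epsilon$ converges in $C^1$, near $(1,u/2,1,0)$, to the map $\Phi_0$ with $\alpha^2=a^2$ and $\beta=b$. The map $\Phi_0$ vanishes at this point, and its derivative there is
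\[
(\dot g,\dot h,\dot a,\dot b)\mapsto(u-\cD)(\dot g,\dot h)-(\dot b,2\dot a),
\]
where $\cD(\dot g,\dot h)=(\dot h+\dot h\circ S^{-1},\ \dot g+\dot g\circ S)$.

On $C(Z)^2$ with the maximum norm, $\|\cD\|\leq2<3$. So we can divide with remainder: every $F=\sum F_ku^k\in\cA^2$ satisfies
\[
F=(u-\cD)\sum_k\sum_{j<k}u^j\cD^{k-1-j}F_k+\sum_k\cD^kF_k,
\]
and both terms depend boundedly on $F$. The decomposition is unique. Indeed, $F\mapsto\sum\cD^kF_k$ annihilates the range of $u-\cD$ and fixes constants, while $u-\cD$ is invertible for $|u|>2$. So the derivative is an isomorphism, and the inverse function theorem applies.
\end{proof}

\noindent{\it Proof of Theorem \ref{discrete}.}
Take $a,b,g,h$ from Lemma \ref{form}, and let $u\in(-2,2)$. For a real solution of (\ref{jacobi}), put
\[
Q_n=\alpha_n^2g_{n+1}\psi_n^2-2\alpha_nh_n\psi_n\psi_{n+1}+\alpha_n^2g_n\psi_{n+1}^2.
\]
The second equation in (\ref{inv}) gives
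\begin{align*}
g_nQ_n&=(1-u^2/4)\psi_n^2+(h_n\psi_n-\alpha_ng_n\psi_{n+1})^2,\\
g_nQ_{n-1}&=(1-u^2/4)\psi_n^2+(h_{n-1}\psi_n-\alpha_{n-1}g_n\psi_{n-1})^2.
\end{align*}
By the first equation in (\ref{inv}) and by (\ref{jacobi}), the last two brackets add up to zero. Since $g$ is close to $1$, it follows that $Q_n$ is constant and $\psi_n$ is bounded.

So for every point of $Y$ and every $E\in(-2\epsilon^2,2\epsilon^2)$, all solutions of $H\psi=E\psi$ are bounded. An open interval on which all solutions are bounded lies in the spectrum and carries purely ac spectrum; see \cite{S}.

It remains to estimate the mass of this interval. For $|u|\leq2$, the operator $H-\epsilon^2u$ is positive definite on the barriers. Its Schur complement on the wells is $\epsilon^2(J(u)-u)$, where $J(u)$ is the Jacobi matrix with coefficients $\alpha_n,\beta_n$. On finite boxes the two have the same number of negative eigenvalues, up to a bounded error. After a change of signs, $J(u)$ tends to the free Jacobi matrix in norm as $\epsilon\to0$. Taking $u=\pm2$, we see that the mass tends to $\mu(Z)$, which is as close to $1/2$ as we wish. \qed

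\begin{thebibliography}{ADZ}

\bibitem[Am]{Am} W. Ambrose, Representation of ergodic flows, Ann. of Math. 42 (1941).

\bibitem[A]{A} A. Avila, On the Kotani-Last and Schr\"odinger conjectures, J. Amer. Math. Soc. 28 (2015); arXiv:1210.6325.

\bibitem[ADZ]{ADZ} A. Avila, D. Damanik, Z. Zhang, Schr\"odinger operators with potentials generated by hyperbolic transformations: I. Positivity of the Lyapunov exponent, arXiv:2011.10146.

\bibitem[B]{B} E. Belokolos, A. Bobenko, V. Enol'skii, A. Its, V. Matveev, Algebro-Geometric Approach to Nonlinear Integrable Equations, Springer, 1994.

\bibitem[CDK]{CDK} J. Chaika, D. Damanik, H. Kr\"uger, Schr\"odinger operators defined by interval exchange transformations, arXiv:0809.3230.

\bibitem[CS]{CS} W. Craig, B. Simon, Subharmonicity of the Lyaponov index, Duke Math. J. 50 (1983).

\bibitem[D]{D} D. Damanik, Schr\"odinger operators with dynamically defined potentials: a survey, arXiv:1410.2445.

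\bibitem[DLS]{DLS} D. Damanik, L. Li, N. Strungaru, Almost periodicity properties arising from the Sodin-Yuditskii theory, arXiv:2610.36403.

\bibitem[DY]{DY} D. Damanik, P. Yuditskii, Counterexamples to the Kotani-Last conjecture for continuum Schr\"odinger operators via character-automorphic Hardy spaces, Adv. Math. 293 (2016).

\bibitem[E]{E} G. El, The thermodynamic limit of the Whitham equations, Phys. Lett. A 311 (2003).

\bibitem[GH]{GH} F. Gesztesy, H. Holden, Soliton Equations and Their Algebro-Geometric Solutions, Vol. I, Cambridge University Press, 2003.

\bibitem[IM]{IM} A. Its, V. Matveev, Schr\"odinger operators with finite-gap spectrum and $N$-soliton solutions of the Korteweg-de Vries equation, Teoret. Mat. Fiz. 23 (1975), 51--68.

\bibitem[J]{J} R. Jewett, The prevalence of uniquely ergodic systems, J. Math. Mech. 19 (1970).

\bibitem[Ko]{Ko} A. Ko\v{c}ergin, On the homology of functions over dynamical systems, Dokl. Akad. Nauk SSSR 231 (1976).

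\bibitem[K]{K} S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984.

\bibitem[Kr]{Kr} W. Krieger, On unique ergodicity, Proc. Sixth Berkeley Symposium, Vol. II, 1972.

\bibitem[M]{M} V. Marchenko, The Cauchy problem for the KdV equation with non-decreasing initial data, in What Is Integrability?, Springer, 1991.

\bibitem[R]{R} C. Remling, The absolutely continuous spectrum of one-dimensional Schr\"odinger operators, Math. Phys. Anal. Geom. 10 (2007), 359--373.

\bibitem[S]{S} B. Simon, Bounded eigenfunctions and absolutely continuous spectra for one-dimensional Schr\"odinger operators, Proc. Amer. Math. Soc. 124 (1996).

\bibitem[T]{T} G. Teschl, Jacobi Operators and Completely Integrable Nonlinear Lattices, Amer. Math. Soc., 2000.

\bibitem[V]{V} S. Venakides, The continuum limit of theta functions, Comm. Pure Appl. Math. 42 (1989).

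\bibitem[VY]{VY} A. Volberg, P. Yuditskii, Kotani-Last problem and Hardy spaces on surfaces of Widom type, Invent. Math. 197 (2014).

\bibitem[YZ]{YZ} J. You, Q. Zhou, Simple counter-examples to Kotani-Last conjecture via reducibility, Int. Math. Res. Not. (2015).

\end{thebibliography}

\end{document}
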